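# Jumps that melt: The stable heat flows of the critical stochastic heat equation with Lévy noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the two-dimensional stochastic heat equation with a multiplicative Lévy noise that has both a critical Gaussian part and a jump part. Under a tightness condition on the renormalized jump sizes, we determine all scaling limits and give a necessary and sufficient condition for convergence. The limits form a new infinite-dimensional family of flows, indexed by measures on the interval $(1,2)$ of stable indices. Whatever the jump measure is, the Gaussian part turns it into a mixture of stable measures. In particular, a Poisson noise with a single jump size can produce an $\alpha$-stable flow for any $\alpha\in(1,2)$. The jumps leave heavy tails in the limit, but its paths are continuous.

## 1. Introduction

A space-time white noise is the sum of a Gaussian part and a jump part. In dimension two the Gaussian part is critical, and work on the stochastic heat equation (SHE) with Lévy noise has had to exclude it [2, 3, 9]. This paper keeps both parts and studies

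$$\partial_tY=\tfrac12\Delta Y+Y(\beta_\varepsilon\dot W_\varepsilon+\dot\Lambda_\varepsilon),\qquad x\in\mathbb R^2. \tag{1.1}$$

Here $\dot W_\varepsilon$ is a Gaussian white noise mollified in space at scale $\varepsilon$, and $\beta_\varepsilon$ lies in the critical window (2.1), with a parameter $\theta\in\mathbb R$ that stays fixed. The noise $\dot\Lambda_\varepsilon$ is an independent centered Lévy white noise with Lévy measure $\lambda_\varepsilon$ on $(0,\infty)$.

Let $Z_{s,t}(x,y)$ be the fundamental solution of (1.1), and let $G_{s,t}(x,y)$ be the one without jumps. We put $Z_{s,t}u(y)=\int u(x)Z_{s,t}(x,y)\,dx$. Convergence of $Z$ means joint convergence in law of finitely many variables $\langle Z_{s,t}\phi,\psi\rangle$ with $\phi,\psi\in C_c^\infty$.

As $\varepsilon\to0$, $G$ converges to the critical stochastic heat flow (SHF) $\mathcal G$ [7, 16]. This limit is a singular measure, and the variable

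$$U=U_\varepsilon=\int G_{0,1}(0,y)\,dy$$

tends to $0$ in probability although its mean is $1$. A jump acts through the value of the solution at one point, so it is not clear that jumps can act on $\mathcal G$ at all. Our first result shows that they can. We write $g_t$ for the heat kernel.

**Theorem A.** *Let $\alpha\in(1,2)$, $\kappa>0$ and $\lambda_\varepsilon(dz)=\kappa\,\mathbf E[U_\varepsilon^\alpha]^{-2}z^{-1-\alpha}dz$. Then $Z$ converges to a family $\mathcal Z_{s,t}(dx,dy)$ of random measures with the following properties.*

*(i) It is translation invariant, has independent increments and mean $g_{t-s}(y-x)\,dx\,dy$, and satisfies the Chapman–Kolmogorov equation*

$$\langle\mathcal Z_{t,t'}\,g_h\,\mathcal Z_{s,t}\phi,\psi\rangle\to\langle\mathcal Z_{s,t'}\phi,\psi\rangle\quad\text{in probability as }h\to0. \tag{1.2}$$

*(ii) The process $\langle\mathcal Z_{s,t}\phi,\psi\rangle$ has a continuous modification in $t$ for fixed $s$, and in $s$ for fixed $t$.*

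*(iii) For $s<t$ and $0\ne\phi\ge0$, the moment $\mathbf E[\langle\mathcal Z_{s,t}\phi,1\rangle^r]$ is finite for $0<r<\alpha$ and infinite for $r>\alpha$.*

We call $\mathcal Z$ the *$\alpha$-stable heat flow*. By (iii), it is not an SHF for any value of $\theta$. Thus properties (i) and (ii) do not single out the SHF, and a characterization such as the one in [16] needs some further hypothesis.

Part (ii) may be surprising, since the noise has heavy-tailed jumps. The explanation is that a jump matters only if the Gaussian noise amplifies it by a diverging factor. It then enters with vanishing mass and grows continuously. The same amplification makes the flow forget the law of the jumps.

**Theorem B.** *For every $\alpha\in(1,2)$ and $\kappa>0$, there are $c_\varepsilon,z_\varepsilon>0$ such that, for the Poisson noise $\lambda_\varepsilon=c_\varepsilon\delta_{z_\varepsilon}$, the solution $Z$ converges to the $\alpha$-stable heat flow of Theorem A.*

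Both theorems are cases of a Lévy–Khintchine theorem for (1.1). For a measure $\lambda$ on $(0,\infty)$ and a random variable $X$, define $\lambda\star X$ on $(0,\infty)$ by $(\lambda\star X)(A)=\int\mathbf P(z|X|\in A)\,\lambda(dz)$. With a prime denoting an independent copy, we call

$$\hat\lambda_\varepsilon=\lambda_\varepsilon\star UU'$$

the *dressed Lévy measure*. Let $\mathcal M$ be the set of finite measures with compact support in $(1,2)$. For $m\in\mathcal M$, put $\lambda^m(dz)=\int z^{-1-\alpha}\,m(d\alpha)\,dz$.

**Condition (T).** There are $1<p<q<2$ with $\limsup_{\varepsilon\to0}\int(z^p\wedge z^q)\,\hat\lambda_\varepsilon(dz)<\infty$.

**Theorem C.** *There are flows $\mathcal Z^m$, $m\in\mathcal M$, with pairwise different laws and $\mathcal Z^0=\mathcal G$, such that the following holds under Condition (T).*

*(i) Every vague limit point of $\hat\lambda_\varepsilon$ equals $\lambda^m$ for some $m\in\mathcal M$.*

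*(ii) $Z$ converges if and only if $\hat\lambda_\varepsilon$ converges vaguely. If $\hat\lambda_\varepsilon\to\lambda^m$, the limit is $\mathcal Z^m$.*

*Every $m\in\mathcal M$ occurs in this way. The law of $\mathcal Z^m$ depends only on $\theta$ and $m$. It has properties (i) and (ii) of Theorem A. If $m\neq0$, it also has property (iii), with $\alpha=\min\operatorname{supp}m$.*

Condition (T) excludes stable indices $\alpha\le1$ and $\alpha=2$, which we do not treat. The moment asymptotics for the SHF in [14] suggest that $\mathbf E[U_\varepsilon^\alpha]=|\log\varepsilon|^{\alpha(\alpha-1)/2+o(1)}$. We neither prove nor use this.

### 1.1. Review of literature

For pure-jump noise, solutions were constructed in [15] under moment conditions, and in [3, 2] in a generality that is optimal for $d\le2$. Chong and Kevei [9] determined their tails and spatial peaks. Their analysis expands the solution in the large jumps, with the solution driven by the rest of the noise as propagator. We start from an expansion of the same kind, with $G$ as propagator. The difficulty is that $G$ has no pointwise limit.

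For Gaussian noise, the critical window goes back to [4], and the phase transition to [6]. The SHF was constructed in [7], shown to satisfy (1.2) in [10], and characterized by four moments in [16]. Further models converging to it are found in [12]. Its singularity and local log-normality are proved in [8].

The approximation of a partition function by independent factors on exponential time scales originates in [6] and was developed in [11, 8, 13]. Section 3 uses that idea. Gu and Tsai [13] use it to prove a central limit theorem for the logarithm of the SHF on small scales, and [5] uses it to construct the critical KPZ process. Our version gives relative errors that are uniform in $\varepsilon$ and in the Lévy measure. To our knowledge, no limit of (1.1) in which both parts of the noise survive was known before.

### 1.2. Overview of the remaining paper

Section 2 sets up the equation and states the second moment bounds, which are the only moment bounds on $G$ that we need. Section 3 analyzes a single jump and proves Theorem C(i). Section 4 controls the interaction between jumps and proves convergence. Section 5 establishes the properties of the limit and completes the proofs of Theorems A–C. The Appendix proves two technical lemmas.

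Constants $c,C$ may change from line to line. They may depend on $\theta$, the mollifier, $p$, $q$ and the bound in (T), but not on $\varepsilon$, which is always small.

## 2. Preliminaries

Let $\varphi$ be a smooth probability density supported in the unit ball. Put $\varphi_\varepsilon=\varepsilon^{-2}\varphi(\cdot/\varepsilon)$, $\dot W_\varepsilon=\varphi_\varepsilon*\dot W$ and

$$\beta_\varepsilon^2=\frac{2\pi}{|\log\varepsilon|}+\frac{\pi(\theta+c_\varphi)}{|\log\varepsilon|^2}, \tag{2.1}$$

where $c_\varphi$ is the constant in [16, (1.6)]. We write $g_tu=g_t*u$ and $g_0=\delta_0$. The kernel $G$ is nonnegative, has mean $g$, and satisfies $G_{t,t'}G_{s,t}=G_{s,t'}$. It has independent increments, and its law is invariant under translations and time reversal. We use two known results, where $\mathrm{LN}(v)$ denotes the law of $e^{\mathcal N(-v/2,v)}$.

**(K1)** [16, Prop. 1.5]. The measures $G_{s,t}(x,y)\,dx\,dy$ converge in law to $\mathcal G_{s,t}$, vaguely on $\mathbb R^4$ and locally uniformly in $(s,t)$.

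**(K2)** [8, Thm. 1.2], combined with scaling covariance and time reversal. For $\varrho>0$ there is $c>0$ such that, if $\upsilon_t$ is the uniform density on the ball of radius $ct^{(1+\varrho)/2}$, then $\langle\mathcal G_{0,t}\upsilon_t,1\rangle\to\mathrm{LN}(\log(1+\varrho))$ in law as $t\to0$.

The formula for the mean controls spatial tails. Hence (K1) also applies when one test function is Gaussian and the other is bounded and continuous.

Let $\mu$ be a Poisson random measure, independent of $W$, with intensity $\nu=\rho_\varepsilon(s)\,ds\,dx\,\lambda_\varepsilon(dz)$. In (1.1) we have $\rho_\varepsilon\equiv1$, but Section 5 needs general deterministic $0\le\rho_\varepsilon\le1$. If $\lambda_\varepsilon$ is finite with compact support in $(0,\infty)$, the fundamental solution is

$$Z_{s,t}(x,y)=\sum_{N\ge0}\int_{s<s_1<\dots<s_N<t}\prod_{i=0}^NG_{s_i,s_{i+1}}(x_i,x_{i+1})\prod_{i=1}^Nz_i\,(\mu-\nu)(ds_i,dx_i,dz_i), \tag{2.2}$$

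where $(s_0,x_0)=(s,x)$ and $(s_{N+1},x_{N+1})=(t,y)$. The series converges absolutely in $L^1$. It is nonnegative, because it equals a positive constant times the same series with $\mu$ in place of $\mu-\nu$.

For general $\lambda_\varepsilon$, we restrict the jumps to $[a,1/a]$ and take the martingale limit as $a\to0$, as in [3, 2]. Restriction preserves (T). By choosing $a=a(\varepsilon)$ small enough, we may therefore assume that $\lambda_\varepsilon$ has compact support. Condition (T) is in force from now on.

For $0<t\le1$, define

$$\bar u_t=\frac1t\int_0^t(g_su)^2ds,\qquad\|u\|_{t,x}^2=\frac1t\int e^{-|y-x|/\sqrt t}\,\bar u_t(y)\,dy,\qquad N_t(u)^2=t\int e^{|y|/\sqrt t}\,\bar u_t(y)\,dy.$$

Thus $\|u\|_{t,x}$ is a local $H^{-1}$ norm at scale $\sqrt t$, while $N_t(u)$ measures a packet of mass near the origin. We have $|\langle u,1\rangle|\le CN_t(u)$ and $N_t(g_t)\le C$. For $\psi\in C_c$, we have $\|\psi\|_{t,x}^2\le C_\psi e^{-|x|/2}$ uniformly in $t$. Put $L(t)=1+\log(1/(t\vee\varepsilon^2))$.

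**Lemma 2.1.** *Let $0<h\le t\le T\le1$.*

*(i) $\operatorname{Var}\langle G_{0,t}u,\psi\rangle\le Ct\int\|u\|_{t,x}^2\|\psi\|_{t,x}^2\,dx$.*

*(ii) If $t\ge T/2$, then $\mathbf E\langle G_{0,t}u,\psi\rangle^2\le CN_T(u)^2\|\psi\|_{T,0}^2$.*

*(iii) $\mathbf E\|G_{0,t}u\|_{h,x}^2\le C\log(2t/h)\,\|u\|_{t,x}^2$.*

*(iv) If $t\le T/2$, then $N_T(u)^2\le C\log(T/t)N_t(u)^2$ and*

$$\mathbf EN_T(G_{t,T}u)^2\le C\Big(1+\frac{\log(T/t)}{L(T)}\Big)\langle u,1\rangle^2+C\Big(\frac tT+\frac1{L(T)}\Big)N_t(u)^2.$$

*(v) If $T\le2\varepsilon^2$, then $\mathbf EN_T(G_{0,T}\delta_0)^2\le C$.*

The proof is in the Appendix.

## 3. The dressing of a jump

A jump at $(s,x)$ is multiplied by a contribution from the Gaussian noise on each time scale before and after $s$. We first show that these contributions are almost independent. We then identify their cumulative effect.

### 3.1. Factorization

Let $\Phi(z)=\int_0^z(w^{p-1}\wedge w^{q-1})\,dw$. This function is convex and comparable to $z^p\wedge z^q$, and $\Phi(\sqrt{\cdot})$ is concave. For a measure $\lambda$ with $\int\Phi\,d\lambda<\infty$ and $X\in L^2$, define the Orlicz norm

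$$\|X\|_\lambda=\inf\Big\{c>0:\int\mathbf E\,\Phi(z|X|/c)\,\lambda(dz)\le1\Big\}.$$

Write $Y\preceq X$ if $\|Y\|_\lambda\le\|X\|_\lambda$ for *every* such $\lambda$. Taking $\lambda=z^{-1-\alpha}dz$ shows that $Y\preceq X$ implies $\|Y\|_{L^\alpha}\le\|X\|_{L^\alpha}$ for $\alpha\in(p,q)$. We use three rules.

- **(R1)** If $X$ is $\mathcal A$-measurable and $\mathbf E[Y^2|\mathcal A]\le X^2$, then $Y\preceq X$.
- **(R2)** $\mathbf E[Y|\mathcal A]\preceq Y$. In particular, one may insert independent factors of mean one on the right of $\preceq$.
- **(R3)** If $Y_i\preceq X_i$ for $i=1,2$, where $Y_1,Y_2$ are independent and $X_1,X_2$ are independent, then $Y_1Y_2\preceq X_1X_2$.

The first two rules are Jensen's inequality. The third follows from $\|Y_1Y_2\|_\lambda=\|Y_1\|_{\lambda\star Y_2}$. By (T), $\|UU'\|_{\lambda_\varepsilon}\le C$.

Suppose that $|f'(y)|\le C\Phi'(|y|)$, that $\|X\|_\lambda,\|Y\|_\lambda\le c$, and that $\|X-Y\|_\lambda\le\eta c$. Since $x\Phi'(y)\le2\Phi(x\vee y)$,

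$$\int\mathbf E|f(zX)-f(zY)|\,\lambda(dz)\le C\eta(c^p+c^q). \tag{3.1}$$

Let $K$ be the first index with $e^{-2^K}\le\varepsilon^2$. Put $t_k=e^{-2^k}$ for $k\le K$ and $t_{K+1}=0$. Write $N_k=N_{t_k}$ and

$$\xi_k=\langle G_{t_{k+1},t_k}g_{t_{k+1}},1\rangle,\qquad P_{j,n}=\xi_j\cdots\xi_{n-1},\qquad\Pi_j=P_{j,K+1}.$$

The $\xi_k$ are independent with mean one. Since $L(t_k)\ge2^{k-1}$ for $k\le K$, Lemma 2.1(iv) and (v) give

$$\mathbf EN_k(G_{t_{k+1},t_k}g_{t_{k+1}})^2\le C,\qquad\mathbf EN_k(G_{t_{k+1},t_k}v)^2\le C2^{-k}N_{k+1}(v)^2, \tag{3.2}$$

the second bound holding for $k<K$ and $\langle v,1\rangle=0$.

**Proposition 3.1.** *There is $k_0$ such that the following holds for $k_0\le j<n\le K+1$ and $2t_j\le T\le1$. Put $Y_n=\Pi_n\langle G_{t_n,T}g_{t_n},\psi\rangle$, so that $Y_{K+1}=\langle G_{0,T}\delta_0,\psi\rangle$.*

*(i) $P_{j,n}\preceq2\langle G_{t_n,T}g_{t_n},1\rangle$. In particular, $\Pi_j\preceq2U$.*

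*(ii) $Y_n\preceq C2^{j/2}\|\psi\|_{T,0}\,\Pi_j$. If $n\le K$, then $Y_{n+1}-Y_n\preceq C2^{(j-n)/2}\|\psi\|_{T,0}\,\Pi_j$.*

*(iii) $N_t(G_{0,t}\delta_0)\preceq CU$ for all $t\le t_{k_0}$.*

*Proof.* **Step 1: A recursion over scales.** Let $u$ depend only on the noise before time $t_n$. If $n=K+1$, take $u=\delta_0$. For $j\le k\le n$, write $G_{t_n,t_k}u=M_kg_{t_k}+v_k$ with $\langle v_k,1\rangle=0$. Then

$$M_k=\xi_kM_{k+1}+\langle G_{t_{k+1},t_k}v_{k+1},1\rangle.$$

Fix $\lambda$, and put $a_k=\|M_kP_{j,k}\|_\lambda$ and $b_k=\|N_k(v_k)P_{j,k}\|_\lambda$, with $b_{K+1}=0$. Condition on the noise outside $[t_{k+1},t_k]$ and use (3.2), (R1) and (R2). This gives

$$\|M_kP_{j,k}-M_{k+1}P_{j,k+1}\|_\lambda\le C_12^{-k/2}b_{k+1},\qquad b_k\le C_1a_{k+1}+C_12^{-k/2}b_{k+1}.$$

If $k_0$ is large, then $\max(a_k,b_k/(2C_1))$ grows by a factor of at most $1+2C_1^22^{-k/2}$ from $k+1$ to $k$. These factors have a bounded product. Therefore

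$$N_j(G_{t_n,t_j}u)\preceq CN_n(u)P_{j,n}, \tag{3.3}$$

where $N_{K+1}(\delta_0)$ is read as $1$. For $u=g_{t_n}$, summing the first inequality also gives $M_j-P_{j,n}\preceq C2^{-j/2}P_{j,n}$.

**Step 2: Conclusion.** For large $k_0$, the last estimate gives $P_{j,n}\preceq2M_j$. Then (i) follows from (R2).

By Lemma 2.1(ii) and (iv), $\mathbf E\langle G_{t_j,T}u,\psi\rangle^2\le C2^jN_j(u)^2\|\psi\|_{T,0}^2$. Together with (R1) and (3.3), this proves the first part of (ii). For the second part, write $Y_{n+1}-Y_n=\langle G_{t_{n-1},T}u,\psi\rangle$ with

$$u=\Pi_{n+1}\,G_{t_n,t_{n-1}}\big(G_{t_{n+1},t_n}g_{t_{n+1}}-\xi_ng_{t_n}\big).$$

The bracket has mass zero, so (3.2) gives $\mathbf E[N_{n-1}(u)^2\,|\,\Pi_{n+1}]\le C2^{-n}\Pi_{n+1}^2$. Now apply (3.3) with $n-1$ in place of $n$.

If $t\le2t_K$, then (iii) follows from Lemma 2.1(v). Otherwise, choose $j$ with $2t_j\le t<2t_{j-1}$. Lemma 2.1(iv) and (3.3) give $N_t(G_{0,t}\delta_0)\preceq CN_j(G_{0,t_j}\delta_0)\preceq C\Pi_j\preceq CU$. ∎

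### 3.2. All jump measures become stable

Put $U_k=\langle G_{t_k,1}g_{t_k},1\rangle$. A bar over $\xi_k$, $P_{j,n}$ or $U_k$ denotes the same quantity for $\mathcal G$. By Lemma 2.1(iv), replacing $\upsilon_t$ in (K2) by a Gaussian density of comparable width causes an error that vanishes in $L^2$. Hence, for fixed $n$,

$$\langle\mathcal G_{t_{k+n},t_k}g_{t_{k+n}},1\rangle\to\mathrm{LN}(n\log2)\quad\text{in law as }k\to\infty. \tag{3.4}$$

In particular, $\bar\xi_k\to\mathrm{LN}(\log2)$.

Apply Proposition 3.1(i) and (ii) with $T=1$ and $\psi=1$ in $L^\alpha$, and let $\varepsilon\to0$. For $k\ge k_0$, the ratio $\|\bar U_n\|_{L^\alpha}/\|\bar P_{k,n}\|_{L^\alpha}$ then lies in $[\frac12,C_k]$ and has increments at most $C_k2^{-n/2}$. So the limit

$$w_k(\alpha)=\lim_{n\to\infty}\big(\mathbf E\bar P_{k,n}^\alpha/\mathbf E\bar U_n^\alpha\big)^2\in[c_k,16]$$

exists uniformly in $\alpha\in(p,q)$. It depends only on $\theta$. Define the partially dressed measures $\lambda_{\varepsilon,k}=\lambda_\varepsilon\star\Pi_k\Pi_k'$.

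**Theorem 3.2.** *Every sequence $\varepsilon\to0$ has a subsequence along which $\hat\lambda_\varepsilon\to\lambda^m$ vaguely, for some finite measure $m$ on $(p,q)$. If $\hat\lambda_\varepsilon\to\lambda^m$, then $\lambda_{\varepsilon,k}\to\lambda^{w_km}$ for all $k\ge k_0$.*

*Proof.* We use the following continuity property. Suppose that $\lambda_n\to\lambda$ vaguely with $\int\Phi\,d\lambda_n$ bounded, and that $X_n\to X$ in law with $\mathbf EX_n^2$ bounded. Then $\lambda_n\star X_n\to\lambda\star X$. Indeed, for $f\in C_c(0,\infty)$ we have $|\mathbf Ef(z|X_n|)|\le C(z^2\wedge1)$, which is $o(\Phi(z))$ at $0$ and at $\infty$.

By Proposition 3.1(i), $\int\Phi\,d\lambda_{\varepsilon,k}\le C$. Along a subsequence, $\lambda_{\varepsilon,k}\to\lambda_k$ for all $k\ge k_0$, and $\lambda_k=\lambda_{k+1}\star\bar\xi_k\bar\xi_k'$.

**Step 1: Each $\lambda_j$ is a mixture of stable measures.** Multiplication is commutative, so for $k\ge j$ and $n\ge1$,

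$$\lambda_j=(\lambda_{k+n}\star\bar P_{j,k}\bar P_{j,k}')\star\bar P_{k,k+n}\bar P_{k,k+n}'.$$

By Jensen's inequality, the $\Phi$-integral of the bracket is at most that of $\lambda_j$. Let $k\to\infty$ along a subsequence. By (3.4), $\lambda_j=\tilde\lambda\star\mathrm{LN}(v)$ for some measure $\tilde\lambda$, where $v=2n\log2$.

Thus, in the variable $y=\log z$, the measure $\lambda_j$ has a continuous density $f$. Moreover, $f(y)e^{y^2/(2v)}$ is the two-sided Laplace transform of a positive measure. Letting $n\to\infty$ shows that all matrices $(f(y_i+y_l))_{i,l}$ are positive semidefinite.

By the Bernstein–Widder theorem [18, Ch. VI], a continuous function on $\mathbb R$ with this property has the form $\int e^{-\alpha y}m_j(d\alpha)$ with $m_j\ge0$. Since $\int\Phi\,d\lambda_j<\infty$, the measure $m_j$ is finite and concentrated on $(p,q)$.

**Step 2: Identification.** We have $\lambda^m\star X=\lambda^{m'}$ with $m'=\mathbf E|X|^\alpha\,m$, and $\lambda^m$ determines $m$. Hence $m_n=(\mathbf E\bar P_{k,n}^\alpha)^{-2}m_k$ for $n>k$. It follows that

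$$\lambda_n\star\bar U_n\bar U_n'\to\lambda^{m_k/w_k}\quad\text{as }n\to\infty.$$

On the other hand, let $f\in C_c^1(0,\infty)$. By Proposition 3.1(ii), (R3) and (3.1), the integrals of $f$ against $\hat\lambda_\varepsilon$ and against $\lambda_{\varepsilon,n}\star U_nU_n'$ differ by at most $C_f2^{-n/2}$. Therefore $\hat\lambda_\varepsilon\to\lambda^{m_k/w_k}$ along the subsequence. Both claims follow. ∎

### 3.3. The Lévy exponent

Let $I=[a,b]$ with $|I|\le t_{k_0}$. For $s\in(a,b)$, put $\tau=(s-a)/2$, $\tau'=(b-s)/2$ and

$$D(s,x)=N_\tau\big(G_{s-\tau,s}(x+\cdot,x)\big)\,N_{\tau'}\big(G_{s,s+\tau'}(x,x+\cdot)\big).$$

Lemma 2.1(ii), Proposition 3.1(iii), time reversal and (R3) give

$$\begin{aligned}&\mathbf E\big[(G_{a,s}u)(x)^2(G_{s,b}^*\psi)(x)^2\,\big|\,D(s,x)\big]\le CD(s,x)^2\|u\|_{\tau,x}^2\|\psi\|_{\tau',x}^2,\\&\int\mathbf E\,\Phi(zD(s,x))\,\lambda_\varepsilon(dz)\le C.\end{aligned} \tag{3.5}$$

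Fix finitely many $\phi_i,\psi_i\in C_c^\infty$. Constants in this subsection may depend on them. Put $\chi(y)=e^{\mathrm iy}-1-\mathrm iy$ and

$$\begin{aligned}F_k(s,x)&=\sum_i(g_{t_k}G_{a,s-t_k}\phi_i)(x)\,(g_{t_k}G^*_{s+t_k,b}\psi_i)(x),\\S_k(s)&=\iint\chi(zF_k(s,x))\,\lambda_{\varepsilon,k}(dz)\,dx.\end{aligned}$$

The case $k=K+1$, which we denote by $S$, involves the original measure $\lambda_\varepsilon$ and no smoothing. Let $I_k=[a+2t_j,b-2t_j]$ with $j=\lfloor k/8\rfloor$.

**Proposition 3.3.** *For $8k_0\le k\le K$, we have $\mathbf E\int_I|S-\mathbf 1_{I_k}S_k|\,ds\le C2^{-k/4}$.*

*Proof.* Since $|\chi(y)|\le C\Phi(|y|)$, (3.5) gives $\mathbf E|S(s)|\le C$. This takes care of $I\setminus I_k$. For $s\in I_k$ and $k\le n\le K$, we will show that $\mathbf E|S_{n+1}(s)-S_n(s)|\le C2^{2j-n/2}$. Summing over $n$ then completes the proof.

Put $\Psi(y)=\int\chi(zy)\,\lambda_{\varepsilon,n+1}(dz)$. It satisfies $|\Psi'(y)|\le C(|y|^{p-1}+|y|^{q-1})$. Let $\eta(x)$ be the product of the two copies of $\xi_n$ centered at $(s,x)$, one running forward and one backward in time. The field $\eta$ is independent of $F_n(s,\cdot)$, and

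$$S_n(s)=\int\mathbf E[\Psi(\eta F_n)\,|\,F_n]\,dx.$$

**Step 1: Splitting off one scale.** Apply Proposition 3.1(ii) on both sides of time $s$, together with (R3). Then use (3.1) with $f=\chi$ and $c=C2^je^{-|x|/2}$. We obtain

$$\mathbf E|\Psi(F_{n+1})-\Psi(\eta F_n)|(s,x)\le C2^{2j-n/2}e^{-|x|/2}.$$

**Step 2: Averaging it out.** Let $\ell=t_n^{1/4}$, so that $\ell>\varepsilon$. Define $\tilde\eta(x)\le\eta(x)$ by keeping, in the Feynman–Kac formula, only the paths that stay within distance $\ell$ of $x$. Then $\tilde\eta$ has range of dependence at most $4\ell$, and $\mathbf E[\eta-\tilde\eta]\le Ce^{-c/\ell^2}$. Since $\mathbf E\eta^2\le C$, interpolation gives $\|\eta-\tilde\eta\|_{L^q}\le Ce^{-c/\ell^2}$.

Lemma 2.1(ii) and (iv) give

$$\mathbf EF_n(s,x)^2\le C4^ne^{-|x|}. \tag{3.6}$$

So replacing $\eta$ by $\tilde\eta$ costs at most $C4^ne^{-c/\ell^2}$ in $L^1$.

Put $H=\Psi(\tilde\eta F_n)-\mathbf E[\Psi(\tilde\eta F_n)|F_n]$ and $r=2/q$. Tile the plane by squares of side $4\ell$ and split them into four classes of separated squares. Within each class, the integrals of $H$ are independent and centered given $F_n(s,\cdot)$. The von Bahr–Esseen inequality [17] and (3.6) give

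$$\mathbf E\Big|\int H\,dx\Big|^r\le C\ell^{2(r-1)}\int\mathbf E|H|^r\,dx\le C4^n\ell^{2(r-1)}.$$

Since $\ell=e^{-2^{n-2}}$, both errors in this step are at most $C2^{-n/2}$. ∎

Suppose now that $\hat\lambda_\varepsilon\to\lambda^m$, and realize (K1) as almost sure convergence. For fixed $k$, the field $F_k$ converges in probability to its analogue $\bar F_k$ for $\mathcal G$. By Theorem 3.2 and (3.6), $\mathbf 1_{I_k}S_k$ converges in $L^1(ds\otimes\mathbf P)$. Proposition 3.3 then gives

$$S\to S^m:=\lim_{k\to\infty}\mathbf 1_{I_k}\iint\chi(z\bar F_k)\,\lambda^{w_km}(dz)\,dx\quad\text{in }L^1(ds\otimes\mathbf P). \tag{3.7}$$

The limit $S^m$ is a function of $\mathcal G$ and $m$ alone.

## 4. Convergence of the flow

The term $N=1$ in (2.2) is the operator $X_I$ given by

$$\langle X_Iu,\psi\rangle=\int_{I\times\mathbb R^2\times(0,\infty)}z\,(G_{a,s}u)(x)\,(G_{s,b}^*\psi)(x)\,(\mu-\nu)(ds,dx,dz),\qquad I=[a,b].$$

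We show that $Z$ is approximated, uniformly in $\varepsilon$, by products of the operators $G_J+X_J$ over short intervals $J$.

### 4.1. Interaction between jumps

Each random operator below has a kernel with $\mathbf E|A(x,y)|\le C_\varepsilon g_t(y-x)$ for some $t$. So it acts on $L^1(\mathbb R^2)$, and all compositions are well defined. Let $\omega_t(x)=(1+|x|/\sqrt t)^{-3}$. For $r\in[p,2]$, put

$$B_{r,t}(u,\psi)^r=t^{r-2}\iint\omega_t(x-y)^r\|u\|_{t,x}^r\|\psi\|_{t,y}^r\,dx\,dy.$$

Let $[A]_{r,t}$ be the best constant in $\|\langle Au,\psi\rangle\|_{L^r}\le[A]_{r,t}B_{r,t}(u,\psi)$.

Let $\mathcal B$ be the space of distributions with $\|u\|_{\mathcal B}^p=\sum_{x\in\mathbb Z^2}\|u\|_{1,x}^p<\infty$. This is the amalgam space $\ell^p(H^{-1})$. It is a separable Banach space in which $C_c^\infty$ is dense and the heat semigroup is strongly continuous. Any fixed scale $t$ in place of $1$ gives an equivalent norm.

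**Lemma 4.1.** *(i) $[A]_{r,t}\le C[A]_{r',t}$ for $r\le r'$, and $[G_{0,t}-g_t]_{2,t}\le C$.*

*(ii) If $A_1,A_2$ are independent, then $[A_2A_1]_{r,t}\le C[A_2]_{r,t}[A_1]_{r,t}$.*

*(iii) If $t$ is fixed and $\sup_\varepsilon[A_\varepsilon-g_t]_{p,t}<\infty$, then $\mathbf E\|A_\varepsilon u\|_{\mathcal B}^p\le C_t\|u\|_{\mathcal B}^p$, and $(A_\varepsilon u)_\varepsilon$ is tight in $\mathcal B$ for each $u$.*

*(iv) If $h,\tau,\tau'\le t$ and $\tau\vee\tau'\ge t/4$, then*

$$\frac1h\iint\omega_h(x-y)^r\|u\|_{\tau,x}^r\|\psi\|_{\tau',y}^r\,dx\,dy\le C\Big(\frac t{\tau\wedge\tau'}\Big)^{r/2}t^{1-r}B_{r,t}(u,\psi)^r.$$

*The same bound holds for $\int\|u\|_{\tau,x}^r\|\psi\|_{\tau',x}^r\,dx$.*

This is proved in the Appendix. Put $\gamma_r=2/r-1$, so that $\gamma_p>\gamma_q>0$, and let $\bar\rho=\sup_s\rho_\varepsilon(s)$. Split $X_I=X_I^p+X_I^q$, where $X_I^p$ is the integral over $\{zD(s,x)>1\}$ and $X_I^q$ is the integral over the complement. Call $A$ *centered* if $\mathbf E[A|W]=0$. Both parts of $X_I$ are centered, because $D$ depends only on $W$.

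**Lemma 4.2.** *Let $I=[a,b]$, $\delta=|I|\le t_{k_0}$ and $r\in\{p,q\}$.*

*(i) $[X_I^r]_{r,\delta}\le C_1\bar\rho^{1/q}\delta^{\gamma_r}$.*

*(ii) Partition $I$ into intervals $J=[J^-,J^+]$ of length $2h$. If each $A_J$ is centered and depends only on the noise in $J$, then*

$$\Big[\sum_JG_{J^+,b}A_JG_{a,J^-}\Big]_{r,\delta}\le C(\delta/h)^{\gamma_r}\log(\delta/h)\max_J[A_J]_{r,h}.$$

*Proof.* (i) Given $W$, apply the von Bahr–Esseen inequality to the Poisson integral. Then use (3.5) and Lemma 4.1(iv):

$$\mathbf E|\langle X_I^ru,\psi\rangle|^r\le C\bar\rho\int_I\int\|u\|_{\tau,x}^r\|\psi\|_{\tau',x}^r\,dx\,ds\le C\bar\rho\,\delta^{2-r}B_{r,\delta}(u,\psi)^r.$$

The time integral converges because $r/2<1$.

(ii) Given $W$, the summands are independent and centered. So the $r$th moment of the sum, tested against $u$ and $\psi$, is at most

$$2\sum_J\mathbf E|\langle A_JG_{a,J^-}u,\,G^*_{J^+,b}\psi\rangle|^r.$$

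In each term the three operators are independent. Put $\tau=(J^--a)\vee h$ and $\tau'=(b-J^+)\vee h$. By Lemmas 2.1(iii) and 4.1(iv), the term is at most

$$C[A_J]_{r,h}^r\log^r(\delta/h)\,(h/\delta)^{r-1}\Big(\frac\delta{\tau\wedge\tau'}\Big)^{r/2}B_{r,\delta}(u,\psi)^r.$$

Finally, $\sum_J(\delta/(\tau\wedge\tau'))^{r/2}\le C\delta/h$. ∎

Let $Z_I^{(n)}$ be the time-ordered product of $G_J+X_J$ over the $2^n$ dyadic subintervals $J$ of $I$ of generation $n$.

**Proposition 4.3.** *There is $\delta_0>0$ such that, if $\delta=|I|\le\delta_0$, then*

$$[Z_I-g_\delta]_{p,\delta}\le C,\qquad[Z_I-G_I-X_I]_{p,\delta}\le C\bar\rho^{2/q},\qquad[Z_I-Z_I^{(n)}]_{p,\delta}\le C(n+1)2^{-n\gamma_q}.$$

*Proof.* Fix $n$. For a dyadic $J\subseteq I$ of generation at most $n$, let $R_J$ be the part of the product that lies over $J$, minus $G_J$. If $J_1,J_2$ are the two halves of $J$, then

$$R_J=G_{J_2}R_{J_1}+R_{J_2}G_{J_1}+R_{J_2}R_{J_1},\qquad X_J=G_{J_2}X_{J_1}+X_{J_2}G_{J_1}.$$

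Iterating gives

$$R_J=X_J+\sum_{H}G_{H^+,J^+}\,R_{H_2}R_{H_1}\,G_{J^-,H^-},$$

where $H$ runs over the dyadic subintervals of $J$ of generation less than $n$.

We split $R_J=R_J^p+R_J^q$ recursively. Assign $X_J^q$ and the products $R_{H_2}^qR_{H_1}^q$ to $R_J^q$, and everything else to $R_J^p$. By conditional independence, all these operators are centered.

We claim that $[R_J^r]_{r,|J|}\le2C_1\bar\rho^{1/q}|J|^{\gamma_r}$. Suppose that this holds for all shorter intervals, and let $|H|=2h$. By Lemma 4.1(i) and (ii), the products for $H$ that are assigned to $R_J^r$ have $[\cdot]_{r,h}$-norm at most $C\bar\rho^{2/q}h^{\gamma_r+\gamma_q}$. Summing Lemma 4.2(ii) over dyadic $h$ gives

$$[R_J^r-X_J^r]_{r,|J|}\le C\bar\rho^{2/q}|J|^{\gamma_r+\gamma_q}.$$

This proves the claim if $\delta_0$ is small. It also proves the first two bounds for $Z_I^{(n)}$ in place of $Z_I$.

Next, compare $n$ with $n+1$. Let $d_l$ be the maximum of $|J|^{-\gamma_r}[R_J^{r,n+1}-R_J^{r,n}]_{r,|J|}$ over $r\in\{p,q\}$ and over $J$ of generation $l$. Subtracting the two recursions and using the same lemmas gives

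$$d_l\le C(n+1-l)(2^{-n}\delta)^{\gamma_q}+C\sum_{l'=l+1}^n(l'-l)(2^{-l'}\delta)^{\gamma_q}d_{l'}.$$

For small $\delta_0$, downward induction on $l$ gives $d_0\le2C(n+1)(2^{-n}\delta)^{\gamma_q}$.

Finally, for fixed $\varepsilon$, the kernel of $Z_J-G_J-X_J$ has first absolute moment at most $C_\varepsilon|J|^2g_{|J|}$. Hence $\langle Z_I^{(n)}u,\psi\rangle\to\langle Z_Iu,\psi\rangle$ in $L^1$, and Fatou's lemma completes the proof. ∎

### 4.2. Passage to the limit

**Theorem 4.4.** *Suppose that $\hat\lambda_\varepsilon\to\lambda^m$ vaguely and $\rho_\varepsilon\to\rho$ weak-$*$ in $L^\infty$. Then $Z$ converges to a family $\mathcal Z^{m,\rho}$ of random measures whose law depends only on $\theta,m,\rho$. The limit has independent increments and mean $g$, and it satisfies (1.2). Moreover, $\langle Z_{s,t}\phi,1\rangle$ is bounded in $L^p$ uniformly in $\varepsilon$.*

*Proof.* **Step 1: One interval.** For $|I|\le t_{k_0}$, the Lévy–Khintchine formula gives

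$$\mathbf E\Big[\exp\Big(\mathrm i\sum_i\langle X_I\phi_i,\psi_i\rangle\Big)\Big|W\Big]=\exp\int_I\rho_\varepsilon S\,ds.$$

By (3.7), the right side converges to $\exp\int_I\rho S^m\,ds$, jointly with $G$. Hence the matrix elements of $G_I$ and $X_I$ converge jointly in law.

**Step 2: Composition.** Let $A_\varepsilon$ satisfy the hypothesis of Lemma 4.1(iii), and suppose that its matrix elements converge in law. By tightness, $A_\varepsilon u$ converges in law in $\mathcal B$, jointly for finitely many $u$. By the moment bound, this remains true when $u$ is replaced by $u_\varepsilon\to u$. It therefore holds for random inputs that are independent of $A_\varepsilon$ and converge in law in $\mathcal B$. So any finite product of independent operators of this kind converges, jointly with its partial products.

**Step 3: Conclusion.** Steps 1 and 2 show that $Z_I^{(n)}$ converges for each $n$. By Proposition 4.3, so does $Z_I$ when $|I|\le\delta_0$. Any finite set of times can be refined to a grid of mesh at most $\delta_0$, and Step 2 then gives the convergence of $Z$. The limit is determined by $\mathcal G$, $S^m$ and $\rho$. It consists of measures because $Z\ge0$.

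We have $\langle Z_Iu,1\rangle=\langle u,1\rangle+\langle(Z_I-g_\delta)u,1\rangle$, and the last term has $L^p$ norm at most $C_\delta\|u\|_{\mathcal B}$. Iterating gives the $L^p$ bound, so the mean is preserved in the limit.

For (1.2), note that $Z_{s,t}\phi$ is tight in $\mathcal B$. Hence $(g_h-1)Z_{s,t}\phi\to0$ in probability as $h\to0$, uniformly in $\varepsilon$. Apply the independent operator $Z_{t,t'}$ and pass to the limit. ∎

For $m\in\mathcal M$, the choice

$$\lambda_\varepsilon=\lambda^{m_\varepsilon},\qquad m_\varepsilon(d\alpha)=\mathbf E[U^\alpha]^{-2}m(d\alpha), \tag{4.1}$$

gives $\hat\lambda_\varepsilon=\lambda^m$. It satisfies (T) whenever $\operatorname{supp}m\subset(p,q)$. We define $\mathcal Z^m=\mathcal Z^{m,1}$. This flow inherits invariance under translations and time reversal from $Z$. For constant $\rho$, we have $\mathcal Z^{m,\rho}=\mathcal Z^{\rho m}$.

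## 5. Properties of the stable heat flows

### 5.1. Continuity

**Theorem 5.1.** *For $\phi,\psi\in C_c^\infty$, the process $t\mapsto\langle\mathcal Z^m_{0,t}\phi,\psi\rangle$ has a continuous modification.*

*Proof.* We may assume $\phi\ge0$. Put $u_t=Z_{0,t}\phi$ and fix $T$. By Doob's inequality, $\mathsf M=\sup_{t\le T+2}\langle u_t,1\rangle$ is bounded in $L^p$. The weak form of (1.1) reads

$$\langle u_t,\psi\rangle=\langle\phi,\psi\rangle+\frac12\int_0^t\langle u_s,\Delta\psi\rangle\,ds+M_t(\psi).$$

The martingale $M(\psi)$ has two properties that we need. First, $d[M(\psi)]\le d[M(\psi')]$ if $|\psi|\le\psi'$. Second, $[M(\psi),M(\psi')]=0$ if the supports are more than $2\varepsilon$ apart.

Choose a smooth $\zeta$ with $\mathbf 1_{[0,1]^2}\le\zeta\le\mathbf 1_{[-1/2,3/2]^2}$. Put $\zeta_i=\zeta(\cdot/\sqrt{t_k}-i)$ for $i\in\mathbb Z^2$. Splitting the indices modulo $3$ gives, for small $\varepsilon$,

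$$d[M(\psi)]\le9\|\psi\|_\infty^2\sum_id[M(\zeta_i)]. \tag{5.1}$$

Let $\Omega_\eta$ be the event that $\langle u_t,\zeta_i\rangle\le\eta$ for all $i$ and all $t<T+1$.

**Step 1: Mass does not concentrate.** Let $v\ge0$ be supported in the support of some $\zeta_i$. Then $g_{t_k/2}v$ is bounded by $C\langle v,1\rangle$ times a translate of $g_{t_k}$. Average out the jumps, and also the Gaussian noise during the first and last $t_k/2$ units of time. Jensen's inequality gives

$$\mathbf E\langle Z_{0,1}v,1\rangle^{1/2}\le C\langle v,1\rangle^{1/2}\,\mathbf EU_k^{1/2}.$$

By Jensen's inequality and (3.4), $\limsup_k\lim_\varepsilon\mathbf EU_k^{1/2}\le2^{-n/8}$ for every $n$. So this limit is $0$.

Let $\tau$ be the first time in $2^{-l}\mathbb Z\cap[0,T+1]$ at which some $\langle u_\tau,\zeta_i\rangle$ exceeds $\eta$. For such an $i$, put

$$Y=\mathbf 1_{\{\tau<\infty\}}\langle Z_{\tau,\tau+1}(\zeta_iu_\tau),1\rangle.$$

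Then $0\le Y\le\mathsf M$, $\mathbf EY\ge\eta\,\mathbf P(\tau<\infty)$ and $\mathbf EY^{1/2}\le C\,\mathbf EU_k^{1/2}$. Interpolate between the moments of order $1/2$ and $p$, and let $l\to\infty$. By right-continuity,

$$\lim_{k\to\infty}\limsup_{\varepsilon\to0}\mathbf P(\Omega_\eta^c)=0\quad\text{for every }\eta>0. \tag{5.2}$$

**Step 2: Tightness.** Choose a convex $f\in C^2[0,\infty)$ with $f(x)=x^2$ on $[0,\eta]$ and $0\le f'\le4\eta$. Let $\tau\le T$ be a stopping time and let $h\le t_k$. Apply Itô's formula to $f(\langle u_t,\zeta_i\rangle)$ on $[\tau,\tau+h]$.

The second-order terms are nonnegative, and on $\Omega_\eta$ they equal the increment of $[M(\zeta_i)]$. Moreover, $\sum_if(\langle u_t,\zeta_i\rangle)\le C\eta\mathsf M$ and $\sum_i|\Delta\zeta_i|\le C/t_k$. Taking expectations and using (5.1),

$$\mathbf E\big[\mathbf 1_{\Omega_\eta}([M(\psi)]_{\tau+h}-[M(\psi)]_\tau)\big]\le C\eta.$$

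By (5.2), this increment tends to $0$ in probability as $\varepsilon\to0$ and $h\to0$, uniformly in $\tau$. Since $[M(\psi)]_{T+1}^{1/2}$ is bounded in $L^p$, the Davis inequality gives $\mathbf E|M_{\tau+h}(\psi)-M_\tau(\psi)|\to0$. By Aldous' criterion [1], $\langle u_\cdot,\psi\rangle$ is tight in the Skorokhod space.

Each jump of $u$ is a single atom, so on $\Omega_\eta$ the jumps of $\langle u_\cdot,\psi\rangle$ are at most $\eta\|\psi\|_\infty$. By (5.2), every limit point is continuous. ∎

### 5.2. Tails and identifiability

Use the approximation (4.1). Let $I=[0,\delta]$ with $\delta\le\delta_0$, and let $0\le\phi\le1$ be a test function. Apply Section 3.3 to the single pair $(\phi,y\phi)$, where $y>0$. Since $\int\chi(zy)z^{-1-\alpha}dz=\Gamma(-\alpha)(-\mathrm iy)^\alpha$, (3.7) becomes

$$\int_IS^m\,ds=\mathcal S^m(y):=\int\Gamma(-\alpha)(-\mathrm iy)^\alpha\,\Sigma_\alpha\,m(d\alpha). \tag{5.3}$$

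Here $\Sigma_\alpha\ge0$ is the $L^1$ limit of

$$\Sigma_{\alpha,k}=w_k(\alpha)\int_{I_k}\int\bar F_k^\alpha\,dx\,ds,$$

with $\bar F_k$ taken at $y=1$. Apply Proposition 3.3 with $m=\delta_\alpha$, and use (3.6). Locally uniformly in $\alpha\in(p,q)$, we get

$$\mathbf E|\Sigma_\alpha-\Sigma_{\alpha,k}|\le C2^{-k/4},\qquad\|\Sigma_{\alpha,k}\|_{L^{2/q}}\le C4^k. \tag{5.4}$$

If $\phi=1$ on a large enough ball, which we now assume, then

$$\inf_\alpha\mathbf E\Sigma_\alpha>0. \tag{5.5}$$

To see this, fix $j$ with $2t_j\le\delta/4$, and let $s\in[\delta/4,3\delta/4]$ and $|x|\le1$. Apply Proposition 3.1(i), and Proposition 3.1(ii) with $\psi=1-\phi(x+\cdot)$, whose norm is small. Each of the two independent factors of $\bar F_k(s,x)$ then has $L^\alpha$ norm at least $\frac14\|\bar P_{j,k}\|_{L^\alpha}$. Finally, $w_k(\mathbf E\bar P_{j,k}^\alpha)^2=w_j\ge c_j$.

**Theorem 5.2.** *Let $m\ne0$, $\alpha_*=\min\operatorname{supp}m$, $t>0$ and $0\ne\phi\ge0$. Then $\mathbf E\langle\mathcal Z^m_{0,t}\phi,1\rangle^r$ is finite for $0<r<\alpha_*$ and infinite for $r>\alpha_*$.*

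*Proof.* Finiteness follows from Theorem 4.4, since any $p\in(1,\alpha_*)$ is admissible.

Suppose that the moment is finite for some $r\in(\alpha_*,2)$. By translation invariance, it is then finite for every nonnegative test function. Let $m'$ be the restriction of $m$ to $[\alpha_*,\alpha_*+\eta]$, and put $p=\alpha_*-\eta$ and $q=\alpha_*+2\eta$. Take $\eta$ so small that $1<p<q<2$, $2p/q\ge3/2$ and $q+2(q-p)<r$. Choose $I\subseteq[0,t]$ and $\phi$ as above, for $m'$.

For constant $\rho\in(0,1]$, the solution for $\rho m'$ is a conditional expectation of the solution for $m$. The resulting convex order passes to the limit by uniform integrability. Hence $\mathbf E\langle\mathcal Z_I^{\rho m'}\phi,\phi\rangle^r\le C$, uniformly in $\rho$.

Write $X_I=Z_I-G_I-(Z_I-G_I-X_I)$ and use $1-\cos(a_1+a_2+a_3)\le3\sum_i(1-\cos a_i)$. Proposition 4.3 gives, for $y\le1$,

$$\lim_{\varepsilon\to0}\mathbf E\big[1-\cos(y\langle X_I\phi,\phi\rangle)\big]\le Cy^r+Cy^2+Cy^p\rho^{3/2}.$$

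On the other hand, $\operatorname{Re}[\Gamma(-\alpha)(-\mathrm i)^\alpha]<0$. So by (5.3) and (5.5), the left side is at least

$$\mathbf E\big[1-e^{\rho\operatorname{Re}\mathcal S^{m'}(y)}\big]\ge c\rho y^q.$$

Choose $\rho=c'y^{2(q-p)}$, with $c'$ small enough to absorb the last term in the upper bound. We obtain $y^{q+2(q-p)}\le Cy^r$ for all $y\le1$, which is false. ∎

**Theorem 5.3.** *If $\mathcal Z^m$ and $\mathcal Z^{m'}$ have the same law, then $m=m'$.*

*Proof.* **Step 1: Thinning.** Fix $\rho\in(0,1)$, and let $\rho_n$ be the indicator of $\bigcup_i[i/n,(i+\rho)/n)$. The flow $\mathcal Z^{m,\rho_n}$ is composed of independent pieces of $\mathcal Z^m$ and $\mathcal G$. By (1.2), its law is determined by the laws of these two flows.

Since $\rho_n\to\rho$ weak-$*$, Theorem 4.4 and a diagonal argument give $\mathcal Z^{m,\rho_n}\to\mathcal Z^{\rho m}$. Hence $\mathcal Z^{\rho m}$ and $\mathcal Z^{\rho m'}$ have the same law.

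**Step 2: First order in $\rho$.** Put $H=\langle\mathcal G_I\phi,\phi\rangle$. By Proposition 4.3,

$$\mathbf E\,e^{\mathrm iy\langle\mathcal Z_I^{\rho m}\phi,\phi\rangle}=\mathbf E\,e^{\mathrm iyH+\rho\mathcal S^m(y)}+O(\rho^{2/q}).$$

As $2/q>1$, differentiating at $\rho=0$ gives

$$\mathbf E\big[e^{\mathrm iyH}(\mathcal S^m(y)-\mathcal S^{m'}(y))\big]=0.$$

Now use (5.4), Hölder's inequality and $\mathbf EH^2<\infty$, and optimize over $k$. This gives $\eta>0$ with $\mathbf E[|e^{\mathrm iyH}-1|\,\Sigma_\alpha]\le Cy^\eta$ for $y\le1$.

Suppose that $m\ne m'$, and let $\alpha_0=\min\operatorname{supp}|m-m'|$. Define the complex measure

$$\varsigma(d\alpha)=\Gamma(-\alpha)(-\mathrm i)^\alpha\,\mathbf E\Sigma_\alpha\,(m-m')(d\alpha).$$

We have shown that $|\int y^\alpha\,\varsigma(d\alpha)|\le Cy^{\alpha_0+\eta}$ for $y\le1$. Therefore the Cauchy transform

$$\int\frac{\varsigma(d\alpha)}{\alpha-\zeta}=\int_0^1y^{-\zeta-1}\int y^\alpha\,\varsigma(d\alpha)\,dy$$

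extends analytically to $\operatorname{Re}\zeta<\alpha_0+\eta$. By Stieltjes inversion, $\varsigma$ vanishes on $(-\infty,\alpha_0+\eta)$. This contradicts (5.5) and the definition of $\alpha_0$. ∎

### 5.3. Proofs of the main theorems

*Proof of Theorems A and C.* Theorem C(i) is contained in Theorem 3.2. The "if" part of Theorem C(ii) follows from Theorem 4.4.

Conversely, suppose that $Z$ converges. By Theorems 4.4 and 5.3, all limit points of $\hat\lambda_\varepsilon$ coincide. By Theorem 3.2, $\hat\lambda_\varepsilon$ converges.

Every $m$ occurs by (4.1). The remaining properties follow from Theorems 4.4, 5.1 and 5.2, with time reversal giving continuity in $s$. Theorem A is the case $m=\kappa\delta_\alpha$. ∎

*Proof of Theorem B.* We choose $z_\varepsilon$ in the manner of a Pólya peak. Fix $1<p<\alpha<q<2$, and put $\Phi_0(z)=z^p\wedge z^q$ and $h_\varepsilon(z)=\mathbf E\,\Phi_0(zUU')$.

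The function $z^{-\alpha}h_\varepsilon(z)$ is continuous and positive, and it vanishes at $0$ and at $\infty$. Let $z_\varepsilon$ be a maximizer. Put

$$c_0=\kappa\int\Phi_0(z)z^{-1-\alpha}dz,\qquad c_\varepsilon=c_0/h_\varepsilon(z_\varepsilon).$$

Then $\int\Phi_0(yz)\,\hat\lambda_\varepsilon(dz)\le c_0y^\alpha$ for all $y>0$, with equality at $y=1$. So (T) holds, and $\hat\lambda_\varepsilon([z,\infty))\le c_0z^{-\alpha}$ for all $z>0$.

Any limit point $\lambda^m$ obeys the same tail bound at both $0$ and $\infty$. This forces $m$ to be a multiple of $\delta_\alpha$. The tail bound also makes $\Phi_0$ uniformly integrable, so $\int\Phi_0\,d\lambda^m=c_0$. Hence $m=\kappa\delta_\alpha$, and Theorem C applies. ∎

## Appendix: Technical results

*Proof of Lemma 2.1.* **Step 1: The two-particle kernel.** Let $V=\beta_\varepsilon^2\,\varphi_\varepsilon*\varphi_\varepsilon(-\cdot)$. It is supported in the ball of radius $2\varepsilon$, and it satisfies $\int V=\beta_\varepsilon^2$ and $V\le C\beta_\varepsilon^2\varepsilon^{-2}$. Put $\mathsf q(r)=\langle V,e^{r(\Delta+V)}V\rangle$ and

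$$a(r)=\|g_{2r}V\|_\infty\le\beta_\varepsilon^2\min\big(C\varepsilon^{-2},(4\pi r)^{-1}\big).$$

The Dyson series gives $\mathsf q\le\beta_\varepsilon^2\sum_{n\ge1}a^{*n}$. By (2.1), for $1\le\varkappa\le\varepsilon^{-2}$,

$$\int_0^\infty e^{-\varkappa r}a(r)\,dr\le1-\frac{\beta_\varepsilon^2}{4\pi}(\log\varkappa-C).$$

So the Laplace transform of $\mathsf q$ is at most $C/\log\varkappa$ for $C'\le\varkappa\le\varepsilon^{-2}$. This gives $\int_0^{2t}\mathsf q\le C/L(t)$ for $t\le1$. By the spectral theorem, $\mathsf q$ is convex. Hence $\mathsf q(r)\le\frac1{2r}\int_0^{2r}\mathsf q\le C/(rL(r))$.

**Step 2: A variance bound.** The second moment of $G$ is the kernel $Q_t$ of the semigroup generated by $\frac12\Delta+V(x_1-x_2)$ on $\mathbb R^4$. Put $f_s=g_su$ and $h_s=g_s\psi$. By Duhamel's formula,

$$\operatorname{Var}\langle G_{0,t}u,\psi\rangle=\int_0^t\langle f_s^{\otimes2},Vh_{t-s}^{\otimes2}\rangle\,ds+\iint_{s+r\le t}\langle f_s^{\otimes2},VQ_rVh_{t-s-r}^{\otimes2}\rangle\,ds\,dr.$$

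Use $|f(x_1)f(x_2)h(y_1)h(y_2)|\le\frac12\sum_if(x_i)^2h(y_i)^2$, and integrate out the other particle.

For $r\le\varepsilon^2$, we have $Q_r\le Cg_r^{\otimes2}$, so the remaining kernel is at most $C\beta_\varepsilon^4\varepsilon^{-2}g_r$. For $r>\varepsilon^2$, the center of mass moves freely with kernel $g_{r/2}$, and both relative positions are at most $2\varepsilon$. So the remaining kernel is at most $C\mathsf q(r)g_r$. Altogether,

$$\operatorname{Var}\langle G_{0,t}u,\psi\rangle\le\int_{[0,t]}\sigma(dr)\int_0^{t-r}\langle g_r(f_s^2),h_{t-s-r}^2\rangle\,ds,$$

where $\sigma([0,t])\le C/L(t)$ and $\sigma$ has density at most $C/(rL(r))$ on $(0,1]$.

One of $r$, $s$ and $t-s-r$ is at least $t/3$. If $r\ge t/3$, use $g_r\le3g_t$ and the density bound. If $s\ge t/3$, Jensen's inequality gives $g_r(f_s^2)\le6g_t(f_v^2)$ for all $v\le t/6$. Hence $g_r(f_s^2)\le Cg_t\bar u_t$, and we use the mass bound. The third case is symmetric. We obtain

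$$\operatorname{Var}\langle G_{0,t}u,\psi\rangle\le\frac{Ct}{L(t)}\langle g_t\bar u_t,\bar\psi_t\rangle. \tag{A.1}$$

Take $\psi=g_s(\cdot-y)$ with $s\le2t$, and use $g_v^2=g_{v/2}/(4\pi v)$. Together with Jensen's inequality for the mean, this gives

$$\operatorname{Var}\big(g_sG_{0,t}u(y)\big)\le\frac{C\log(1+t/s)}{L(t)}\,g_{3t}\bar u_t(y),\qquad(g_{s+t}u)^2\le Cg_{3t}\bar u_t. \tag{A.2}$$

**Step 3: The five estimates.** Part (i) follows from (A.1) and $g_{t/2}\bar u_t(x)\le C\|u\|_{t,x}^2$.

For (ii), bound the variance by (A.1) and $g_t(x-y)\le CT^{-1}e^{(|x|-|y|)/\sqrt T}$. Bound the mean $\langle g_{t/2}u,g_{t/2}\psi\rangle$ by the weighted Cauchy–Schwarz inequality.

Part (iii) follows by integrating (A.2) over $s\le h$ and $y$, using

$$(h^{-1}e^{-|\cdot|/\sqrt h})*g_{3t}\le Ct^{-1}e^{-|\cdot|/\sqrt t}.$$

For (iv), write $u=\langle u,1\rangle g_t+v$. The function $f=g_{t/2}v$ has mass zero, and $\int e^{|y|/\sqrt t}f^2\le CN_t(u)^2/t$. For $t\le s\le2T$, put $s'=s-t/2$ and write

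$$g_sv=\int f(y')\,[g_{s'}(\cdot-y')-g_{s'}]\,dy'.$$

In $L^2(e^{|y|/\sqrt T}dy)$, the bracket has norm at most $Cs^{-1}|y'|e^{|y'|/(2\sqrt T)}$. Since $T\ge2t$, the Cauchy–Schwarz inequality gives

$$\int e^{|y|/\sqrt T}(g_su)^2\,dy\le Cs^{-1}\langle u,1\rangle^2+Cts^{-2}N_t(u)^2.$$

Integrating in $s$ yields

$$\begin{aligned}N_T(u)^2&\le C\log(T/t)\langle u,1\rangle^2+CN_t(u)^2,\\N_T(g_{T-t}u)^2&\le C\langle u,1\rangle^2+C(t/T)N_t(u)^2.\end{aligned}$$

By (A.2), $\mathbf EN_T(G_{t,T}u-g_{T-t}u)^2\le CN_T(u)^2/L(T)$. These three bounds prove (iv).

Part (v) follows from $Q_T\le Cg_T^{\otimes2}$. ∎

*Proof of Lemma 4.1.* (i) Both $\|u\|_{t,x}$ and $\omega_t(x)$ change by a bounded factor when $x$ moves by $\sqrt t$. So $B_{r,t}$ is comparable to $t$ times the $\ell^r$ norm of $\omega_t(x-y)\|u\|_{t,x}\|\psi\|_{t,y}$ over the lattice $\sqrt t\,\mathbb Z^4$. This norm decreases in $r$, which proves the first claim. The second claim is Lemma 2.1(i).

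(ii) and (iii). Fix $x$. An orthonormal basis of the weighted $L^2$ space in the definition of $\|\cdot\|_{t,x}$ yields functions $\psi_n\in L^1$ with $\|v\|_{t,x}^2=\sum_n\langle v,\psi_n\rangle^2$. By Parseval's identity,

$$\sum_n\|\psi_n\|_{t,y}^2=t^{-4}\int_0^t\!\int_0^t\!\iint e^{-(|x'-x|+|y'-y|)/\sqrt t}\,g_{s+s'}(x'-y')^2\,dx'dy'ds\,ds'\le Ct^{-2}e^{-|x-y|/(2\sqrt t)}.$$

Test $Au$ against $\sum_{n\le N}\pm\psi_n$ with independent signs, use Khintchine's inequality, and let $N\to\infty$. This gives

$$\mathbf E\|Au\|_{t,x}^r\le C[A]_{r,t}^r\,\frac1t\int\omega_t(x-y)^r\|u\|_{t,y}^r\,dy. \tag{A.3}$$

Since $\omega_t^r*\omega_t^r\le Ct\,\omega_t^r$, conditioning on $A_1$ proves (ii). Summing (A.3) over $x$ with $A=A_\varepsilon-g_t$ proves the moment bound in (iii).

The same argument, restricted to $n>N$, shows that $\mathbf E(\sum_{n>N}\langle Au,\psi_n\rangle^2)^{p/2}\to0$ uniformly in $\varepsilon$. The spatial tails are uniformly small by (A.3). Tightness in $\mathcal B$ follows.

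(iv) By symmetry, let $\tau'\ge t/4$. Then $\|\psi\|_{\tau',y}\le4\|\psi\|_{t,y}$. The kernel $h^{-1}\omega_h^r$ has bounded mass, and outside the ball of radius $\sqrt t$ it is at most $Ct^{-1}\omega_t^r$. So the $y$-integral is at most

$$Ct^{-1}\int\omega_t(x-y)^r\|\psi\|_{t,y}^r\,dy.$$

This expression also bounds $\|\psi\|_{t,x}^r$, and it changes by a bounded factor when $x$ moves by $\sqrt t$. Finally, the definitions give

$$\frac1t\int_{|x'-x|\le\sqrt t}\|u\|_{\tau,x'}^2\,dx'\le C\,\frac t\tau\,\|u\|_{t,x}^2.$$

Hölder's inequality completes the proof. ∎
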